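\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cN{\mathcal N}
\def\cK{\mathcal K}
\def\cT{\mathcal T}
\def\1{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\allowdisplaybreaks

\begin{document}

\title[Poisson statistics for weakly dependent potentials]
{Poisson eigenvalue statistics for Schr\"odinger operators with weakly dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the local eigenvalue statistics of one-dimensional Schr\"odinger operators with bounded, geometrically weakly dependent potentials are Poisson at almost every level where the Lyapunov exponent is positive. No Wegner or Minami estimate is assumed, and the density of states may be singular. The doubling map and the cat map are covered for every non-constant H\"older sampling function and every non-zero coupling. For them the unfolded spacings also follow the exponential law. The proofs use blocks and a coupling whose resolution is tuned to the distance between the blocks.
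\end{abstract}

\section{Introduction}
This paper carries the Poisson law for eigenvalues from independent potentials to weakly dependent ones. Let $(V_n)_{n\in\Z}$ be a bounded stationary real sequence and let $H$ act on $\ell^2(\Z)$ by
$$
(Hu)(n)=u(n+1)+u(n-1)+V_nu(n).
$$
Denote by $\lambda_{1,n}<\dots<\lambda_{n,n}$ the eigenvalues of its restriction to $\{1,\dots,n\}$, by $N$ the integrated density of states and by $L$ the Lyapunov exponent. When the $V_n$ are independent with a bounded density and $N'(E)>0$, the theorem of Minami \cite{Mi}, which follows the work of Molchanov \cite{Mo}, gives
\begin{equation}\label{minami}
\sum_{j=1}^n\delta_{n(\lambda_{j,n}-E)}\ \Longrightarrow\ \text{Poisson process of intensity }N'(E).
\end{equation}
The proof cuts the sample into independent blocks. Wegner's estimate bounds the probability that a block has an eigenvalue in a small interval, and Minami's estimate bounds the probability that it has two.\\

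Later work has relaxed these ingredients. Germinet and Klopp \cite{GK} and Klopp \cite{Kl1} study the unfolded eigenvalues $N(\lambda_{j,n})$ and their spacings, assuming independence at a distance together with Wegner and Minami estimates. In dimension one, Klopp \cite{Kl2} deduces an estimate of Minami's type from Wegner's estimate and localization. Bourgain \cite{Bo} treats some singular single-site laws through the regularity of $N$, and Hislop and Nakano \cite{HN} consider random polymer models.\\

These works all use independent variables and at least H\"older regularity of $N$. Neither is at hand for a potential $V_n=g\,f(T^n\omega)$ sampled along a chaotic map $T$. Such a sequence need not be mixing in the probabilistic sense, and its past may determine its future. Bourgain and Schlag \cite{BS} prove localization for the doubling map and the cat map at small coupling $g$. Avila, Damanik and Zhang show that $L$ vanishes only on a discrete set for every non-constant H\"older $f$ \cite{ADZ1}. They obtain large deviations and localization when $f$ is small or locally constant \cite{ADZ2}. Peng, Wang and Piao \cite{PWP} treat monotone $f$ at large coupling. As far as we know, the eigenvalue statistics of these models at arbitrary coupling have remained an open problem.\\

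We solve it under a geometric weak dependence condition, stated in Section \ref{prel}. Theorem \ref{main} in Section \ref{poisson} gives
\begin{equation}\label{unfolded}
\sum_{j=1}^n\delta_{n(N(\lambda_{j,n})-t)}\ \Longrightarrow\ \text{Poisson process of intensity }1
\end{equation}
for almost every level $t$ at which $L$ is positive. It also gives \eqref{minami} at almost every energy where $L$ and $N'$ are positive. Section \ref{ex} shows that for the doubling map and the cat map, with any non-constant H\"older $f$ and any $g\ne0$, \eqref{unfolded} holds for almost every $t\in(0,1)$. In Section \ref{spac} we obtain for these models the spacing law of a single sample: for all $s>0$,
$$
\frac1n\#\big\{j<n:\ n\big(N(\lambda_{j+1,n})-N(\lambda_{j,n})\big)>s\big\}\longrightarrow e^{-s}\quad\text{in probability.}
$$

The method comes from Wintenberger's proof of Bernstein's inequality for weakly dependent series \cite{W}. There, distant blocks are exchanged for independent ones by Kantorovich--Rubinstein duality. The exchange is tested on one Lipschitz function, and the block length is chosen according to the parameter of that function. Here the test functions locate eigenvalues, and the parameter is the resolution in energy. Two blocks at distance $d$ are nearly independent down to the resolution $e^{-\kappa d}$. The probability of a coincidence of eigenvalues at this resolution is summable in $d$, because the density of states has finite logarithmic energy. This summability takes the place of the Wegner and Minami estimates. All proofs are in Section \ref{pf}.

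\section{Preliminaries: coupling, transfer matrices and density of states}\label{prel}
Throughout, $(V_n)$ is strictly stationary, $|V_n|\le b$ and $\Sigma=[-b-2,b+2]$. We write $V_I=(V_n)_{n\in I}$, and Lipschitz constants in the variables $V_n$ refer to the supremum norm. For an interval $\Lambda\subset\Z$, $H_\Lambda$ is the restriction of $H$ to $\Lambda$ and $\cN_\Lambda(J)$ is the number of its eigenvalues in $J\subset\R$. The canonical basis of $\ell^2(\Z)$ is $(e_n)$.

\subsection{The weak dependence condition}
Let $V^*$ be an independent copy of $V$.
\begin{dfn}
The potential satisfies {\bf (W)} if there are $C_0,c>0$ such that
\begin{equation}\label{W}
\big|\E h(V_I,V_{I'})-\E h(V_I,V^*_{I'})\big|\le C_0(|I|+|I'|)(1+\Lip h)\,e^{-cr}
\end{equation}
for all $r\ge1$, all finite intervals $I,I'\subset\Z$ at distance at least $r$ and all Lipschitz functions $h:[-b,b]^I\times[-b,b]^{I'}\to[0,1]$.
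\end{dfn}
By Kantorovich--Rubinstein duality, this says that the two blocks can be coupled with two independent blocks up to an exponentially small error. Only the dual form \eqref{W} is used below. Both blocks may be perturbed by the coupling, which is why invertible maps are allowed. Condition {\bf (W)} implies ergodicity.

\subsection{Transfer matrices}
For $z\in\mathbb C$ and integers $x<y$, put
$$
M(x,y;z)=T_y\cdots T_{x+1},\qquad T_n=\begin{pmatrix}z-V_n&-1\\1&0\end{pmatrix},\qquad
Y(x,y;z)=\frac{\ln\|M(x,y;z)\|}{y-x},
$$
where $\|\cdot\|$ is the Hilbert--Schmidt norm. If $(Hu)(n)=zu(n)$ for $x<n\le y$, then $U(n)=(u(n+1),u(n))^{\top}$ satisfies $U(y)=M(x,y;z)U(x)$. Let $a=\ln(2b+5)$. For $|z|\le b+4$ we have $\|T_n\|\le e^a$ and $\|M\|\ge1$, so a telescoping sum gives
\begin{equation}\label{lipY}
0\le Y(x,y;z)\le a,\qquad Y(x,y;z)\text{ is $e^{a(y-x)}$-Lipschitz in $z$ and in $V_{(x,y]}$.}
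\end{equation}
Put $L_\ell(E)=\E Y(0,\ell;E)$. By subadditivity, $L_{2^i}(E)$ decreases to $L(E)\ge0$.

\subsection{The density of states}
Let $\mu$ be the spectral measure of $H$ at $e_0$, let $\nu=\E\mu$ and let $N(E)=\nu((-\infty,E])$. We use the following standard facts, see \cite{CL}. The eigenvalues of $H$ are simple. For $\mu$-almost every $E$, the equation $Hu=Eu$ has a non-zero polynomially bounded solution. The function $N$ is continuous, and $n^{-1}\E\cN_{[1,n]}((-\infty,E])\to N(E)$. Thouless' formula reads $L(E)=\int\ln|E-E'|\,\nu(dE')$. Since $L\ge0$, it gives
\begin{equation}\label{energy}
\sup_{E\in\Sigma}\int\ln^+\frac1{|E-E'|}\,\nu(dE')<\infty.
\end{equation}
For $0<t<1$ let $Q(t)=\min\{E:N(E)\ge t\}$. Then $N(Q(t))=t$, and $Q$ maps Lebesgue measure to $\nu$. We set
$$
\cT=\{t\in(0,1):\ L(Q(t))>0\}.
$$

\section{Poisson statistics around a fixed level}\label{poisson}

\subsection{A limit theorem of Minami's type}
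\begin{thm}\label{main}
Assume {\bf (W)}. The convergence \eqref{unfolded} holds for Lebesgue-almost every $t\in\cT$. The convergence \eqref{minami} holds for Lebesgue-almost every $E$ such that $L(E)>0$ and $N'(E)>0$.
\end{thm}
Convergence is in distribution, for the vague topology. The proof is in Subsection \ref{pfmain}.

\subsection{The variance terms and the eigenfunctions}
We need two auxiliary results. The first is used in place of a large deviation estimate for transfer matrices.
\begin{prop}\label{var}
Under {\bf (W)}, the variances $v_i(E)=\Var Y(0,2^i;E)$ satisfy
$$
\sup_{E\in\Sigma}\sum_{i\ge0}v_i(E)<\infty.
$$
\end{prop}
The second lets us attach a position to each eigenvalue. The localization theorems quoted in the introduction do not apply under {\bf (W)}, so we prove the statement we need.
\begin{prop}\label{loc}
Under {\bf (W)}, almost surely, $\mu$-almost every $E$ with $L(E)>0$ is an eigenvalue of $H$ with an exponentially decaying eigenfunction.
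\end{prop}
These are proved in Subsections \ref{pfvar} and \ref{pfloc}.

\subsection{Remarks on Theorem \ref{main}}
Unfolding cannot be avoided in general. The measure $\nu$ may be singular, as for Bernoulli potentials at large coupling \cite{CKM}, and then the second assertion is empty while the first is not.\\

The only regularity of $N$ that we use is \eqref{energy}, which holds for every bounded ergodic potential. Continuity of $L$ is not needed. In exchange, the exceptional levels are not identified: the theorem says nothing about a prescribed $t$, and it gives no rate.\\

The last step of the proof follows Leadbetter's scheme for exceedances of dependent sequences \cite{LLR}, which combines long range independence with absence of clusters. The main difficulty is to exclude clusters, because an eigenvalue is not a local function of the potential at the scale $1/n$ of the unfolded spacings. This is done in Lemmas \ref{pair}, \ref{partners} and \ref{oneblock}.

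\section{Examples}\label{ex}

\subsection{Continuous functions of mixing sequences}
Let $(\zeta_n)$ be a stationary sequence. Its coefficient of absolute regularity $\beta(r)$ is the total variation distance between the joint law of $(\zeta_n)_{n\le0}$ and $(\zeta_n)_{n\ge r}$ and the product of their laws.
\begin{prop}\label{holder}
Let $V_n=F((\zeta_{n+i})_{i\in\Z})$ with $F$ bounded and measurable. Assume that for some $C,\alpha>0$ we have $\beta(r)\le Ce^{-\alpha r}$, and $|F(x)-F(y)|\le Ce^{-\alpha m}$ whenever $x_i=y_i$ for all $|i|\le m$. Then {\bf (W)} holds.
\end{prop}
See Subsection \ref{pfholder}. This covers bounded functions of stationary geometrically ergodic Markov chains and independent potentials with any bounded law.

\subsection{Dynamical systems}
\begin{cor}\label{dyn}
Let $(\Omega,T,\P)$ be one of the following:
\begin{itemize}
\item a topologically mixing subshift of finite type having a fixed point, with the Gibbs measure of a H\"older function;
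\item the doubling map on $\R/\Z$, with Lebesgue measure;
\item the cat map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on $\R^2/\Z^2$, with Lebesgue measure.
\end{itemize}
Let $V_n=g\,f(T^n\omega)$ with $f$ H\"older and non-constant and $g\neq0$. Then {\bf (W)} holds and $\nu(L=0)=0$. Hence \eqref{unfolded} holds for almost every $t\in(0,1)$.
\end{cor}
Indeed, in the first case the coordinates are geometrically absolutely regular \cite{Bowen}, so Proposition \ref{holder} applies. Theorem 1.1 of \cite{ADZ1} states that $\{L=0\}$ is discrete when $f$ is H\"older and non-constant, the subshift has a fixed point, and the ergodic measure has full support and local product structure. Gibbs measures have these properties, and $\nu$ has no atoms. The other two cases reduce to the first through the usual H\"older codings, see \cite[Section 7]{ADZ1}. For the doubling map we use the two-sided binary shift, which does not change the law of $(V_n)_{n\ge1}$.

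\subsection{Potentials with a causal coupling}
Suppose that for all $r,q\ge1$ there is a copy $(V_i')_{r\le i<r+q}$ of $(V_i)_{r\le i<r+q}$, independent of $(V_i)_{i\le0}$, with $\sum_i\E|V_i-V_i'|\le Cqe^{-cr}$. Then \eqref{W} is immediate. By the conditional duality of Dedecker, Prieur and Raynaud de Fitte \cite{DPR}, such copies exist when the $\tau$-dependence coefficients decay geometrically. The contracting Markov chains considered in \cite{W} give examples.

\section{The case $\nu(L=0)=0$: level spacings}\label{spac}
When $\cT$ has full measure, an average over the levels yields a statement about one sample of the potential.
\begin{thm}\label{spacing}
Assume {\bf (W)} and $\nu(L=0)=0$. For every $s>0$,
$$
\frac1n\#\big\{1\le j<n:\ n\big(N(\lambda_{j+1,n})-N(\lambda_{j,n})\big)>s\big\}\longrightarrow e^{-s}\quad\text{in probability.}
$$
\end{thm}
The proof is in Subsection \ref{pfspacing}. The theorem applies to all the models of Corollary \ref{dyn}. For independent potentials with a regular law, almost sure convergence is known \cite{GK,Kl1}. We do not obtain it under {\bf (W)}.

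\section{Proofs}\label{pf}
The letter $C$ denotes constants that may change from line to line.

\subsection{Proof of Theorem \ref{main}}\label{pfmain}
We take Proposition \ref{loc} for granted here. In this subsection, an eigenvalue of $H$ always means one with $L(E)>0$. These can be enumerated measurably \cite{GoKe}. By Proposition \ref{loc} and stationarity, almost surely each of them has an exponentially decaying normalized eigenfunction $\psi_E$. Its \emph{centre} $x(E)$ is the leftmost point where $|\psi_E|$ is maximal; such centres go back to \cite{DJLS}. Let $\Pi(\Lambda,J)$ be the number of eigenvalues in $J$ with centre in $\Lambda$. Stationarity gives
\begin{equation}\label{intensity}
\E\Pi(\{0\},J)=\sum_{x\in\Z}\E\sum_{\substack{E\in J\\x(E)=0}}|\psi_E(x)|^2
=\E\sum_{E\in J}|\psi_E(0)|^2=\nu(J\cap\{L>0\}).
\end{equation}

\subsubsection*{Pairs of eigenvalues}
For an integer $m\ge1$, call $E$ \emph{$m$-localized} if $|\psi_E(y)|\le me^{-|y-x(E)|/m}$ for all $y$. Then $\sum_y|\psi_E(y)|\le3m^2$, so $|\psi_E(x(E))|\ge\theta:=1/(3m^2)$. By Bessel's inequality, at most $\theta^{-2}$ such eigenvalues share a centre. Put $\kappa=\min\{1/(4m),c/20\}$, and let $J^d$ be the closed $e^{-\kappa d}$-neighbourhood of a set $J$.

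\begin{lemma}\label{pair}
There are $d_m\ge1$ and $C_m$ such that, for $d\ge d_m$ and compact sets $J,J'$, the probability that there are $m$-localized eigenvalues $E\in J$ and $E'\in J'$ with centres $0$ and $d$ is at most
$$
C_m\big(\nu(J^d)\,\nu(J'^d)+e^{-4\kappa d}\big).
$$
\end{lemma}
\begin{proof}
Let $I=\Z\cap[-d/3,d/3]$, $\eta=\theta e^{-\kappa d}/2$ and
$$
D=\min\big\{\|(H-E)\phi\|:\ E\in J,\ \phi\text{ supported in }I,\ \|\phi\|\le1,\ |\phi(0)|\ge\theta\big\}.
$$
This is a $1$-Lipschitz function of $V_I$. If an $m$-localized $E\in J$ has centre $0$, the choice $\phi=\1_I\psi_E$ gives $D\le Ce^{-d/(3m)}$, which is at most $\eta/2$ for large $d$.

Conversely, suppose $D\le\eta$, let $\phi$ be a minimizer and let $P$ be the spectral projection of $H$ on $J^d$. Then $\|(1-P)\phi\|\le\eta e^{\kappa d}=\theta/2$, so
$$
\mu(J^d)^{1/2}=\|Pe_0\|\ge|\langle e_0,P\phi\rangle|\ge\theta/2 .
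$$
Markov's inequality gives $\P(D\le\eta)\le4\theta^{-2}\nu(J^d)$.

Let $F=\min\{1,(2-2D/\eta)^+\}$, and define $F'$ in the same way from $J'$ and the centre $d$. The probability to be bounded is at most $\E FF'$. The two blocks are at distance at least $d/3$, so \eqref{W} yields
$$
\E FF'\le16\theta^{-4}\nu(J^d)\nu(J'^d)+Cd\,e^{\kappa d-cd/3}.
$$
The last term is $O(e^{-4\kappa d})$ because $c\ge20\kappa$.
\end{proof}

A \emph{$d$-cell} is an interval $A=[ie^{-\kappa d},(i+1)e^{-\kappa d}]$, $i\in\Z$, that meets $\Sigma$. Let $\widehat A=N(A^d)$, an interval of length $w(A)=\nu(A^d)$. Two $d$-cells, possibly equal, are \emph{linked} if
$$
\dist(\widehat A,\widehat{A'})\le\max\{w(A),w(A')\}.
$$
Two distinct $m$-localized eigenvalues whose centres are at distance $d$ are \emph{partners} if $d<d_m$ or if they lie in linked $d$-cells.

\begin{lemma}\label{partners}
Almost surely, every $m$-localized eigenvalue has finitely many partners.
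\end{lemma}
\begin{proof}
Fix $d$ and a cell $A$. If $A'$ is linked to $A$ and $w(A')\le w(A)$, then $\widehat{A'}$ lies in the interval of length $5w(A)$ concentric with $\widehat A$. Almost every point is covered at most three times by the intervals $\widehat{A'}$. Hence the sum of these $w(A')$ is at most $15w(A)$, and
$$
\sum_{A,A'\text{ linked}}w(A)w(A')\le30\sum_Aw(A)^2\le90\,(\nu\otimes\nu)\big(|E-E'|\le3e^{-\kappa d}\big).
$$
By \eqref{energy}, the right side is summable in $d$. There are $O(e^{2\kappa d})$ pairs of cells, so the error terms of Lemma \ref{pair} add up to $O(e^{-2\kappa d})$. By the Borel--Cantelli lemma, only finitely many $d$ give a pair of partners with centres $0$ and $\pm d$. Each site is the centre of at most $\theta^{-2}$ $m$-localized eigenvalues, and stationarity concludes the proof.
\end{proof}

Call $E$ \emph{$(m,p)$-good} if it is $m$-localized and $|E-E'|\ge1/p$ for all its partners $E'$. Let $\Pi_{m,p}$ be the part of $\Pi$ that counts these eigenvalues. By \eqref{intensity} there is a function $0\le f_{m,p}\le1$ on $(0,1)$ such that
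$$
\E\Pi_{m,p}(\{0\},[E,E'])=\int_{N(E)}^{N(E')}f_{m,p}(u)\,du .
$$
Every eigenvalue is $m$-localized for large $m$. By Lemma \ref{partners}, every $m$-localized eigenvalue is $(m,p)$-good for large $p$. Monotone convergence, first in $p$ and then in $m$, gives
\begin{equation}\label{supf}
\sup_{m,p}f_{m,p}=1\quad\text{almost everywhere on }\cT.
\end{equation}

\subsubsection*{The boundary terms}
The next lemma will show that the ends of the sample create no extra eigenvalue near a typical level.
\begin{lemma}\label{shift}
For all but countably many $E$ with $L(E)>0$, the sequence
$$
\xi_\ell(E)=\E\cN_{[1,\ell]}((-\infty,E])-\ell N(E)
$$
has a finite limit $\xi(E)$.
\end{lemma}
\begin{proof}
Exclude the energies that are, with positive probability, eigenvalues of $H_\Lambda$ for some finite interval or half-line $\Lambda$. They are atoms of the mean spectral measure at an endpoint of $\Lambda$, so there are countably many.

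By Oseledets' theorem there are almost surely two independent solutions $u^\pm$ of $Hu=Eu$, decaying exponentially at $\pm\infty$. They are unique up to scalars, and $|U^+(\ell)|/|U^-(\ell)|\to0$ as $\ell\to+\infty$. Let $u^0$ be the solution with $u^0(0)=0$ and $u^0(1)=1$. By the choice of $E$, almost surely $u^-$ has no zero, $u^0$ has no zero on $[1,\infty)$, and $u^0=\alpha u^-+\alpha'u^+$ with $\alpha\ne0$. Normalize $u^-(1)=1$ and put $\tau=u^-(0)$.

Let $S^0_\ell$ and $S^-_\ell$ be the numbers of sign changes of $u^0$ and $u^-$ on $[1,\ell+1]$. By Sturm's rule, they count the eigenvalues above $E$ of $H_{[1,\ell]}$ and of $H_{[1,\ell]}+\tau e_1e_1^\top$. Interlacing gives $S_\ell^--S^0_\ell\in\{0,\sgn\tau\}$, and comparing parities,
$$
S^-_\ell-S^0_\ell=\sgn(\tau)\,\1\{u^0(\ell+1)/u^-(\ell+1)<0\}.
$$
The sequence $|u^-(\ell+1)|/|U^-(\ell)|$ is stationary and positive. Hence $u^0(\ell+1)/u^-(\ell+1)\to\alpha$ in probability, and $\E(S_\ell^--S_\ell^0)$ converges.

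The sign changes of $u^-$ form a stationary sequence, so $\E S^-_\ell$ is proportional to $\ell$. Since $\E S^0_\ell/\ell\to1-N(E)$, we get $\E S_\ell^-=\ell(1-N(E))$. Therefore $\xi_\ell(E)=\E(S^-_\ell-S^0_\ell)$.
\end{proof}

\subsubsection*{Regular levels}
By \eqref{energy}, $k\,\nu([E-e^{-k},E+e^{-k}])\to0$ as $k\to\infty$, for every $E\in\Sigma$. Call $t\in\cT$ \emph{regular} if:
\begin{itemize}
\item[(a)] $Q$ is differentiable at $t$;
\item[(b)] $t$ is a density point of a compact set $\mathcal C\subset\cT$ containing $t$, such that $\xi\circ Q$ is continuous on $\mathcal C$ and, uniformly for $E\in Q(\mathcal C)$, we have $\xi_\ell(E)\to\xi(E)$ and $k\,\nu([E-e^{-k},E+e^{-k}])\to0$;
\item[(c)] $t$ is a Lebesgue point of every $f_{m,p}$, and $\sup_{m,p}f_{m,p}(t)=1$.
\end{itemize}
By Lemma \ref{shift}, \eqref{supf} and the theorems of Lebesgue, Egorov and Lusin, almost every $t\in\cT$ is regular.

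A \emph{window} at $t$ is a sequence of intervals $J_n=[E_n^-,E_n^+]$ such that $n(N(E_n^\pm)-t)$ converges to a finite limit $s^\pm$. Its \emph{width} is $s^+-s^-$.

\begin{lemma}\label{window}
Let $J_n$ be a window of width $s$ at a regular level $t$, and let $\Lambda_n$ be intervals of $\Z$ with $|\Lambda_n|/n\to\alpha>0$.
\begin{itemize}
\item[(i)] For every $\rho>0$, moving $E_n^\pm$ by at most $e^{-\rho n}$ does not change $s^\pm$.
\item[(ii)] $\E\cN_{\Lambda_n}(J_n)\to\alpha s$.
\item[(iii)] $\E|\cN_{\Lambda_n}(J_n)-\Pi(\Lambda_n,J_n)|\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $t$ is a density point of $\mathcal C$, there are $u_n^\pm,v_n^\pm\in\mathcal C$ with $u_n^\pm<N(E_n^\pm)<v_n^\pm$ and $n(v_n^\pm-u_n^\pm)\to0$. Then $Q(u^\pm_n)<E^\pm_n<Q(v^\pm_n)$. By (b),
$$
u_n^\pm-o(1/n)\le N(E_n^\pm-e^{-\rho n})\le N(E_n^\pm+e^{-\rho n})\le v_n^\pm+o(1/n),
$$
which is (i). With $\ell=|\Lambda_n|$, property (b) also gives
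\begin{equation}\label{upper}
\E\cN_{\Lambda_n}(J_n)\le\ell(v_n^+-u_n^-)+\xi_\ell(Q(v_n^+))-\xi_\ell(Q(u_n^-))\longrightarrow\alpha s .
\end{equation}
By \eqref{intensity}, $\limsup\E\Pi(\Lambda_n,J_n)\le\alpha s$ as well. This settles the case $s=0$.

Let $s>0$, and fix $m,p$ and $0<\eta<\alpha/2$. Let $\Lambda_n'$ be the set of sites at distance at least $\eta n$ from $\Z\setminus\Lambda_n$. Let $J_n'$ be $J_n$ shortened by $e^{-\eta n/(2m)}$ at each end, with midpoint $z_n$ and half-length $r_n$. Put $Z_n=\Pi_{m,p}(\Lambda_n',J_n')$, so that $Z_n\le\theta^{-2}|\Lambda_n|$. A unit vector $\psi$ in the span of the corresponding eigenfunctions has norm at most $\varepsilon_n=C\sqrt n\,e^{-\eta n/m}$ outside $\Lambda_n$. Thus
$$
\|(H_{\Lambda_n}-z_n)\1_{\Lambda_n}\psi\|\le r_n+2\varepsilon_n,\qquad\|\1_{\Lambda_n}\psi\|\ge1-\varepsilon_n .
$$
For large $n$ the ratio of these two bounds is at most the half-length of $J_n$. The min-max principle then gives $\cN_{\Lambda_n}(J_n)\ge Z_n$. Clearly $\Pi(\Lambda_n,J_n)\ge Z_n$ too.

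By (i) and (c), $\E Z_n\to(\alpha-2\eta)sf_{m,p}(t)$, and this limit can be made arbitrarily close to $\alpha s$. Together with the two upper bounds, this proves (ii) and (iii).
\end{proof}

\subsubsection*{The blocks}
For an integer $R\ge1$, let $\Lambda^i_n=\Z\cap((i-1)n/R,\,in/R]$, $1\le i\le R$.

\begin{lemma}\label{oneblock}
Let $J_n$ be a finite union of windows at the same regular level $t$, with disjoint intervals $[s^-,s^+]$ and total width $s$. Then
$$
\epsilon(R):=\limsup_{n\to\infty}\sum_{i=1}^R\Big|\P\big(\cN_{\Lambda^i_n}(J_n)>0\big)-\frac sR\Big|
$$
tends to $0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Choose $S$ with $N(J_n)\subset[t-S/n,t+S/n]$ for large $n$. By (a), $J_n$ has diameter $O(1/n)$. Fix $m,p$, and take $n$ so large that this diameter is less than $1/p$. Then two $(m,p)$-good eigenvalues in $J_n$ are never partners. In particular $\Pi_{m,p}(\{x\},J_n)\le1$. Let $G_x$ be the event that it equals $1$.

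Suppose that $G_x$ and $G_{x+d}$ both occur, with eigenvalues $E$ and $E'$. Then $d\ge d_m$, and $d$-cells $A\ni E$ and $A'\ni E'$ are not linked. Hence
$$
\max\{w(A),w(A')\}<\dist(\widehat A,\widehat{A'})\le2S/n .
$$
This has two consequences. First, $A^d$ and $A'^d$ are disjoint, so $e^{-\kappa d}\le|E-E'|=O(1/n)$. Second, $E$ and $E'$ belong to the union $B$ of the $d$-cells that meet $J_n$ and have $w\le2S/n$. Since $N(B^d)\subset[t-3S/n,t+3S/n]$, we have $\nu(B^d)\le6S/n$. Lemma \ref{pair} with $J=J'=B$ now gives
$$
\P(G_x\cap G_{x+d})\le C/n^2\quad\text{for all }d\ge1,
$$
where $C$ depends on $m$, $S$ and $t$ but not on $R$.

By Lemma \ref{window}(iii), (c) and Bonferroni's inequality,
$$
\liminf_n\P\big(\cN_{\Lambda_n^i}(J_n)>0\big)\ge\liminf_n\P\Big(\bigcup_{x\in\Lambda_n^i}G_x\Big)\ge\frac{s\,f_{m,p}(t)}R-\frac C{R^2}.
$$
By Lemma \ref{window}(ii), the upper limit of the same probability is at most $s/R$. So $\epsilon(R)\le s(1-f_{m,p}(t))+C/R$. Let $R\to\infty$ and use (c).
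\end{proof}

\begin{lemma}\label{factor}
Let $J_n$ be a finite union of windows at regular levels, not necessarily the same. For fixed $R$,
$$
\P\big(\cN_{[1,n]}(J_n)=0\big)-\prod_{i=1}^R\P\big(\cN_{\Lambda_n^i}(J_n)=0\big)\longrightarrow0 .
$$
\end{lemma}
\begin{proof}
The count $\Pi$ is additive in the centres. By Lemma \ref{window}(iii), with probability tending to one, $\cN_{[1,n]}(J_n)$ vanishes exactly when all the $\cN_{\Lambda^i_n}(J_n)$ do.

Fix $0<\eta<1/R$, and remove the last $\lceil\eta n\rceil$ sites of $\Lambda_n^i$ to get $\widetilde\Lambda_n^i$. By Lemma \ref{window}(iii) and \eqref{intensity}, this changes the event $\{\cN_{\Lambda_n^i}(J_n)=0\}$ on a set of probability at most $C\eta+o(1)$. Put
$$
F_i=\min\big\{1,\ e^{c\eta n/2}\dist\big(\operatorname{spec}H_{\widetilde\Lambda_n^i},J_n\big)\big\}.
$$
This differs from $\1\{\cN_{\widetilde\Lambda^i_n}(J_n)=0\}$ only if an eigenvalue of the block lies within $e^{-c\eta n/2}$ of an endpoint of one of the windows. By Lemma \ref{window}(i), these neighbourhoods are windows of width $0$. By (ii), that event has probability $o(1)$.

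Each $F_i$ is an $e^{c\eta n/2}$-Lipschitz function of its block, and the blocks are at distance at least $\eta n$. Applying \eqref{W} $R-1$ times gives
$$
\E\prod_iF_i-\prod_i\E F_i=O(ne^{-c\eta n/2}).
$$
Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\subsubsection*{Conclusion}
Let $J_n$ be as in Lemma \ref{oneblock} and let $R\ge s$. By the last two lemmas,
$$
\limsup_n\big|\P(\cN_{[1,n]}(J_n)=0)-(1-s/R)^R\big|\le\epsilon(R).
$$
Letting $R\to\infty$, and using Lemma \ref{window}(ii), we obtain
\begin{equation}\label{void}
\P\big(\cN_{[1,n]}(J_n)=0\big)\to e^{-s},\qquad\E\cN_{[1,n]}(J_n)\to s .
\end{equation}
By Kallenberg's criterion \cite[Theorem A.1]{LLR}, point processes on $\R$ converge to a homogeneous Poisson process if their means and their probabilities of having no point converge to the Poisson values on every finite union of bounded half-open intervals. Endpoints play no role, since they correspond to windows of width $0$. Taking the windows $N^{-1}([t+s^-/n,t+s^+/n])$ in \eqref{void} proves \eqref{unfolded} at every regular $t$.

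The set of $E$ such that $L(E)>0$ and $N(E)$ is not regular is $\nu$-null. Its intersection with $\{N'>0\}$ is therefore Lebesgue-null. If $N(E)$ is regular and $0<N'(E)<\infty$, then $[E+s^-/n,E+s^+/n]$ is a window at $N(E)$ of width $N'(E)(s^+-s^-)$. So \eqref{void} also proves \eqref{minami}.\qed

\subsection{Proof of Proposition \ref{var}}\label{pfvar}
Fix $E\in\Sigma$, an integer $K\ge(a+2)/c$ and $R=2^p\ge8K+4$. Let $\ell=2^i$ and $Y_k=Y((k-1)\ell,k\ell;E)$. If $|k-k'|>K$, then \eqref{lipY} and \eqref{W}, applied to $Y_kY_{k'}/a^2$, bound the covariance of $Y_k$ and $Y_{k'}$ by $C\ell e^{(a-cK)\ell}\le Ce^{-\ell}$. The average $\overline Y$ of $Y_1,\dots,Y_R$ thus satisfies
$$
\Var\overline Y\le\frac{2K+1}R\,v_i+Ce^{-\ell}\le\frac{v_i}4+Ce^{-\ell}.
$$
By submultiplicativity, $\Delta=\overline Y-Y(0,R\ell;E)$ lies in $[0,a]$. Hence $\E\Delta^2\le a(L_\ell-L_{R\ell})$, and
$$
v_{i+p}\le2\Var\overline Y+2\E\Delta^2\le\frac{v_i}2+Ce^{-2^i}+2a\big(L_{2^i}-L_{2^{i+p}}\big).
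$$
Sum over $0\le i\le n$. The last terms telescope and contribute at most $2pa^2$, while $v_0,\dots,v_{p-1}\le a^2$. So $\sum_{i\le n+p}v_i\le\frac12\sum_{i\le n}v_i+C$, with $C$ independent of $E$ and $n$.\qed

\subsection{Proof of Proposition \ref{loc}}\label{pfloc}
The three-point inequality below is an elementary relative of the avalanche principle \cite{GS}. Counting the intervals of bad energies by the degree of a polynomial is a device of \cite{BG,BS}. For independent potentials, a statement valid at all energies and close to Step 1 is proved in \cite{GoKl}.

\subsubsection*{A three-point inequality}
Put
$$
\chi_\ell(x;z)=2Y(x-\ell,x+\ell;z)-\max\{Y(x-\ell,x;z),Y(x,x+\ell;z)\}-\frac{\ln2}\ell .
$$
For $|z|\le b+4$ this is $3e^{2a\ell}$-Lipschitz in $z$ and in $V$. If $(Hu)(n)=zu(n)$ for $x-\ell<n\le x+\ell$, then
\begin{equation}\label{three}
|U(x)|\le e^{-\ell\chi_\ell(x;z)}\max\{|U(x-\ell)|,|U(x+\ell)|\}.
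\end{equation}
Indeed, let $A=M(x-\ell,x;z)$ and $B=M(x,x+\ell;z)$, so that $e^{\ell\chi_\ell}=\|BA\|/(2\max\{\|A\|,\|B\|\})$. Let $v,w$ be an orthonormal basis of $\mathbb C^2$ with $U(x)$ proportional to $v$. Since $\det A=1$, we have $|w^*A|=|A^{-1}v|$. The identity $BA=(Bv)(v^*A)+(Bw)(w^*A)$ then gives $\|BA\|\le|Bv|\,\|A\|+\|B\|\,|A^{-1}v|$, and \eqref{three} follows.

\subsubsection*{The scales}
Let $\gamma>0$. Let $\cK\subset\Sigma$ be a compact set on which $L\ge11\gamma$, and on which $L_{2^i}\to L$ and $v_i\to0$ uniformly. By Proposition \ref{var} and Egorov's theorem, countably many such sets cover $\{L>0\}$ up to a $\nu$-null set. A $\nu$-null set is almost surely $\mu$-null, so it suffices to treat one $\cK$.

In this subsection $\kappa=\min\{\gamma/3,c\}$, and $\sigma\ge\max\{16,128a/\kappa\}$ is a power of $2$. For large $j$, put
$$
k_j=16^j,\qquad\ell_j=k_j/\sigma,\qquad\delta_j=e^{-\kappa k_j},\qquad
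\Gamma_j=\{x\in\ell_j\Z:\ k_j\le|x|<k_{j+1}\}.
$$
Then $\Gamma_j$ has $30\sigma$ points and
\begin{equation}\label{resol}
e^{2a\ell_{j+1}}\le\delta_j^{-1/4}.
\end{equation}
For $x\in\Gamma_j$ write $\chi_x=\chi_{\ell_j}(x;\cdot)$, and let
$$
\underline\chi_j=\min\{\chi_x:\ x\in\Gamma_j,\ |x|\le3k_j\}.
$$
This depends only on the potential in the two blocks $B_j^\pm=\pm[k_j/2,4k_j]$.

For $E\in\cK$ and large $j$, we have $L_{\ell_j}(E)+\ell_j^{-1}\ln2\le L(E)+\gamma$. If the three variables $Y$ defining $\chi_x(E)$ are within $\gamma$ of their means, then $\chi_x(E)\ge L(E)-4\gamma\ge7\gamma$. Chebyshev's inequality gives, for $E\in\cK$ and $x\in\Gamma_j$,
\begin{equation}\label{fixed}
\P(\chi_x(E)<7\gamma)\le q_j(E):=\gamma^{-2}\big(2\Var Y(0,\ell_j;E)+\Var Y(0,2\ell_j;E)\big).
\end{equation}
The $q_j$ tend to $0$ uniformly on $\cK$, their sum is bounded on $\Sigma$, and $q_j$ is $Ce^{2a\ell_j}$-Lipschitz on $\Sigma$.

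We use two continuous cutoffs, each affine between its two constant values. The function $\varphi_1$ equals $0$ below $2\gamma$ and $1$ above $3\gamma$. The function $\varphi_2$ equals $1$ below $5\gamma$ and $0$ above $6\gamma$.

\subsubsection*{Step 1: almost surely, every $E\in\cK$ satisfies $\underline\chi_j(E)\ge4\gamma$ for infinitely many $j$}
Fix a large $j_0$ and $n\ge1$, and put
$$
h=\max_{E\in\cK}\ \min_{j_0<j\le j_0+n}\varphi_2(\underline\chi_j(E)).
$$
Replace the blocks by independent copies one at a time, from the outside in, taking $B_j^+$ and then $B_j^-$ at each scale. When $B_j^\pm$ is replaced, the blocks not yet replaced lie in an interval at distance at least $k_j/4$ from it. With the copies already made held fixed, $h$ is $Ce^{2a\ell_j}$-Lipschitz, and $2a\ell_j\le ck_j/64$. By \eqref{W}, the replacements change $\E h$ by at most
$$
\eta(j_0)=C\sum_{j>j_0}k_je^{-ck_j/8}.
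$$

After the replacements, the sets $\mathcal I_j=\{E\in\R:\underline\chi_j(E)\le6\gamma\}$ are independent. Each set $\{\chi_x\le6\gamma\}$ is the union of two sets of the form $\{P\le0\}$, where $P$ is a monic polynomial in $E$ of degree $4\ell_j$. So $\mathcal I_j$ is compact and has at most $240k_j$ components. By \eqref{fixed}, if $j_0$ is large then $\P(E\in\mathcal I_j)\le1/32$ for all $E\in\cK$ and $j>j_0$.

If $h>0$, the set $\cK\cap\bigcap_j\mathcal I_j$ has a smallest element $E^*$. Consider the components of the sets $\mathcal I_j$ that contain $E^*$. Let $y$ be the largest of their left endpoints, and say it comes from $\mathcal I_i$. Then $[y,E^*]$ lies in every $\mathcal I_j$, so $E^*=\min(\cK\cap[y,\infty))$. Thus $E^*$ is one of at most $240k_i$ points of $\cK$ determined by $\mathcal I_i$, and it lies in the other $n-1$ sets. By independence,
$$
\P(h>0)\le\sum_{i=j_0+1}^{j_0+n}240\,k_i\,32^{-(n-1)}\longrightarrow0\qquad(n\to\infty).
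$$
For the original potential, it follows that with probability at most $\eta(j_0)$ some $E\in\cK$ has $\underline\chi_j(E)<4\gamma$ for all $j>j_0$. These events increase with $j_0$ and $\eta(j_0)\to0$, so they are all null.

\subsubsection*{Step 2: from one scale to the next}
Let $j$ be large, $k=k_j$, $\delta=\delta_j$ and $x\in\Gamma_{j+1}$. We show that the set
$$
\mathcal B_x=\{E\in\cK:\ \underline\chi_j(E)\ge4\gamma,\ \chi_x(E)<4\gamma\}
$$
satisfies
\begin{equation}\label{step2}
\E\mu(\mathcal B_x)\le2\int q_{j+1}\,d\nu+C\delta_j^{1/4}.
\end{equation}
Let $\cK_\delta$ be the closed $\delta$-neighbourhood of $\cK$, and let
$$
w(E)=\pi^{-1}\operatorname{Im}\langle e_0,(H-E-i\delta)^{-1}e_0\rangle .
$$
This is the convolution of $\mu$ with the Poisson kernel of parameter $\delta$. Define $\widetilde w$ in the same way from $H_\Lambda$, where $\Lambda=(-2k,2k]$. Both are probability densities. We first check that
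\begin{equation}\label{local}
|w(E)-\widetilde w(E)|\le\delta\qquad\text{if }E\in\cK_\delta\text{ and }\underline\chi_j(E)\ge2\gamma .
\end{equation}
Put $z=E+i\delta$. By \eqref{resol}, $\underline\chi_j(z)\ge\gamma$. The vector $u=(H-z)^{-1}e_0$ has norm at most $1/\delta$ and solves the eigenvalue equation away from $0$. Applying \eqref{three} $\sigma$ times, starting from $\pm2k$, gives $|U(\pm2k)|\le e^{-\gamma k}/\delta\le\delta^2$. Since
$$
(H_\Lambda-z)\1_\Lambda u=e_0-u(2k+1)e_{2k}-u(-2k)e_{-2k+1}
$$
and $\|(H_\Lambda-z)^{-1}\|\le1/\delta$, we obtain \eqref{local}.

Put $F=\varphi_1\circ\underline\chi_j$ and $G=\varphi_2\circ\chi_x$. By \eqref{resol}, $F=G=1$ within distance $\delta$ of $\mathcal B_x$. The Poisson kernel gives mass $1/2$ to $[-\delta,\delta]$, so by \eqref{local},
$$
\mu(\mathcal B_x)\le2\int_{\cK_\delta}FGw\,dE\le2h+C\delta,\qquad h:=\int_{\cK_\delta}F\widetilde w\,G\,dE\in[0,1].
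$$
The factor $F\widetilde w$ depends on the block $[-4k,4k]$, and $G$ depends on a block at distance at least $11k$ from it. By the resolvent identity, $h$ is $C\delta^{-2}$-Lipschitz. Since $\kappa\le c$, \eqref{W} and then \eqref{local} give
$$
\E h\le\int_{\cK_\delta}\E(F\widetilde w)\,\E G\,dE+C\delta\le\int_{\cK_\delta}\E w\ \E G\,dE+C\delta .
$$
Let $E\in\cK_\delta$, and choose $E''\in\cK$ within $\delta$ of $E$. If $G(E)>0$ then $\chi_x(E'')<7\gamma$. So by \eqref{fixed} and \eqref{resol},
$$
\E G(E)\le q_{j+1}(E'')\le q_{j+1}(E')+C\delta^{1/4}
$$
for all $E'\in\Sigma$ with $|E-E'|\le\delta^{1/2}$. Finally, $\E w$ is the convolution of $\nu$ with the Poisson kernel, whose mass outside $[-\delta^{1/2},\delta^{1/2}]$ is at most $\delta^{1/2}$. This proves \eqref{step2}.

\subsubsection*{Step 3: decay}
By Proposition \ref{var}, the bounds \eqref{step2} are summable over $j$ and $x\in\Gamma_{j+1}$. Almost surely, then, $\mu$-almost every $E\in\cK$ lies in finitely many $\mathcal B_x$. For such an $E$, Step 1 and induction on $j$ give $j_1$ such that $\chi_x(E)\ge4\gamma$ for all $x\in\Gamma=\bigcup_{j\ge j_1}\Gamma_j$. We may assume that $Hu=Eu$ has a non-zero polynomially bounded solution $u$.

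If $x\in\Gamma_j$, then $x\pm\ell_j\in\Gamma_{j-1}\cup\Gamma_j\cup\Gamma_{j+1}$. Start from $x\in\Gamma$ and move repeatedly to whichever of these two neighbours has the larger $|U|$, as long as the current point is in $\Gamma$. By \eqref{three}, after steps of total length $D$ we are at a point $x'$ with
$$
|U(x)|\le e^{-4\gamma D}|U(x')|,\qquad|x'|\le|x|+D .
$$
If the walk never stopped, the polynomial bound would force $U(x)=0$, which is impossible. So it stops at some $|x'|<k_{j_1}$, and $|U(x)|\le Ce^{-4\gamma|x|}$. Between $x\in\Gamma_j$ and the next point of $\Gamma$ away from the origin, $|U|$ grows by a factor at most $e^{a\ell_j}\le e^{\gamma|x|}$. Hence $u$ decays exponentially.\qed

\subsection{Proof of Proposition \ref{holder}}\label{pfholder}
We may assume $r\ge3$. Let $m=\lfloor r/3\rfloor$ and $V_n^{(m)}=\E(V_n\mid\zeta_{n-m},\dots,\zeta_{n+m})$. Then $|V_n-V_n^{(m)}|\le Ce^{-\alpha m}$ almost surely. Replacing $V$ by $V^{(m)}$ changes each expectation in \eqref{W} by at most $Ce^{-\alpha m}\Lip h$. The blocks $V_I^{(m)}$ and $V_{I'}^{(m)}$ depend on coordinates of $\zeta$ at distance at least $m$. For them the difference of the two expectations is at most $\beta(m)$.\qed

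\subsection{Proof of Theorem \ref{spacing}}\label{pfspacing}
Almost every $t\in(0,1)$ is now regular. Fix $s>0$, and put
$$
J_n(t)=N^{-1}([t,t+s/n]),\qquad G_n(s)=\int_0^1\1\{\cN_{[1,n]}(J_n(t))=0\}\,dt .
$$
By \eqref{void}, $\E G_n(s)\to e^{-s}$. The second moment is $\E G_n(s)^2=\iint\pi_n(t,t')\,dt\,dt'$, where $\pi_n(t,t')$ is the probability that $H_{[1,n]}$ has no eigenvalue in $J_n(t)\cup J_n(t')$.

Fix $R\ge2s$. Let $\rho_{n,i}(t,t')$ be the probability that $H_{\Lambda_n^i}$ has an eigenvalue in $J_n(t)$ and one in $J_n(t')$. A given energy lies in $J_n(t)$ for a set of $t$ of measure at most $s/n$. Therefore
$$
\iint\rho_{n,i}(t,t')\,dt\,dt'\le\big(|\Lambda_n^i|\,s/n\big)^2\longrightarrow s^2/R^2 .
$$
Let $\epsilon_t(R)$ be the quantity of Lemma \ref{oneblock} for the window $J_n(t)$. Lemma \ref{factor}, with inclusion--exclusion in each block, gives for regular $t$ and $t'$
$$
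\limsup_n\Big(\big|\pi_n(t,t')-(1-2s/R)^R\big|-\sum_{i=1}^R\rho_{n,i}(t,t')\Big)\le\min\{1,\epsilon_t(R)+\epsilon_{t'}(R)\}.
$$
The expression in parentheses is at most $1$, so Fatou's lemma yields
$$
\limsup_n\big|\E G_n(s)^2-(1-2s/R)^R\big|\le\frac{s^2}R+\iint\min\{1,\epsilon_t(R)+\epsilon_{t'}(R)\}\,dt\,dt'.
$$
The right side tends to $0$ as $R\to\infty$. Thus $\E G_n(s)^2\to e^{-2s}$, and $G_n(s)\to e^{-s}$ in probability.

Put $x_j=nN(\lambda_{j,n})$ for $1\le j\le n$, with $x_0=0$ and $x_{n+1}=n$. The function
$$
\widetilde G_n(s)=\frac1n\sum_{j=0}^n(x_{j+1}-x_j-s)^+
$$
differs from $G_n(s)$ by at most $s/n$. For $0<\eta<s$,
$$
\frac{\widetilde G_n(s)-\widetilde G_n(s+\eta)}\eta\le\frac1n\#\{0\le j\le n:\ x_{j+1}-x_j>s\}\le\frac{\widetilde G_n(s-\eta)-\widetilde G_n(s)}\eta .
$$
Let $n\to\infty$ and then $\eta\to0$. The indices $j=0$ and $j=n$ contribute at most $2/n$, and the theorem follows.\qed

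\end{document}
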